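\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[breaklinks]{hyperref}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Chebyshev's problem over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a number field of degree $m$, and let $f$ be a polynomial over its
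ring of integers which does not split into linear factors over $k$. About $B^m$
integers $z$ of $k$ have all their conjugates bounded by $B$, and Chebyshev's
method finds prime factors of the values $f(z)$ only slightly beyond this number.
We prove that $\Nm_{k/\Q}f(z)$ has a prime factor larger than $B^{m+c}$ for a
positive proportion of these $z$, where $c=c(k,f)>0$. Nothing is assumed about
$k$, or about the degree or the Galois group of $f$. The main step is a power
saving for multilinear Weyl sums over the roots of $f$ modulo ideals of $k$.
A reciprocity formula and repeated differencing turn these into multilinear
Kloosterman sums in a finite ring. We estimate the latter by an elementary lemma
on the reversal of a random walk.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

An irreducible polynomial with no fixed divisor is expected to take infinitely
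many prime values. Chebyshev's problem measures how far one can go in this
direction. Write $P^+(n)$ for the greatest prime factor of a non-zero integer $n$.
For an irreducible $f\in\Z[t]$ of degree $g\geq2$, the problem asks for lower
bounds for
\begin{equation*}
P_f(x):=\max_{1\leq n\leq x}P^+(f(n)).
\end{equation*}
The primes up to $x$ are easy to account for, since the arguments $n$ are evenly
distributed modulo each of them. The difficulty lies in passing the number of
arguments.

Chebyshev showed that $P_f(x)/x\to\infty$ for $f(t)=t^2+1$, and Nagell
\cite{nagell} treated general $f$. After work of Erd\H{o}s \cite{erdos} and of
Erd\H{o}s and Schinzel \cite{es}, Tenenbaum \cite{tenenbaum} proved that
\begin{equation*}
P_f(x)>x\exp\left((\log x)^{a}\right)\qquad(a<2-\log4,\ x>x_0(f,a)).
\end{equation*}
A gain of a power,
\begin{equation}\label{power}
P_f(x)>x^{1+c},
\end{equation}
was first obtained by Hooley \cite{hooley2}, for quadratic polynomials; see
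\cite{di} and \cite{merikoski} for some of the later exponents. Hooley
\cite{hooley3} also reduced \eqref{power} for $t^3+2$ to a hypothesis on short
Kloosterman sums. Heath-Brown \cite{hb} then proved it unconditionally, and
Ermoshin \cite{ermoshin} extended this to monic cubics. Dartyge \cite{dartyge},
de la Bret\`eche \cite{breteche}, and Dartyge and Maynard \cite{dm} handled
quartic polynomials with certain Galois groups. The cubic and quartic arguments
lead to a short exponential sum to a large modulus, and they need that modulus to
factor in a suitable way. This is the source of the restrictions on the degree and
on the Galois group.

The same barrier is met in several variables. If each of $m$ variables has size
$B$, then there are about $B^m$ arguments, and they cannot be evenly distributed
among more than $B^m$ residue classes. For irreducible binary forms, for instance,
Greaves \cite{greaves} found prime factors larger than $B^{2-\eps}$.

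In this paper we settle the analogue of \eqref{power} over an arbitrary number
field. Let $k$ have degree $m$ and ring of integers $\cO$, and let $f\in\cO[t]$
be irreducible over $k$ of degree at least two. Let $z$ run over the integers of
$k$ whose conjugates are bounded by $B$. The classical argument produces a prime
ideal of norm $\gg B^m\log B$ dividing some $f(z)$. Theorem \ref{main} gives a
rational prime larger than $B^{m+c}$ dividing the norm of $f(z)$, and it does so
for a positive proportion of $z$.

Our concern is with a general ground field, although the proof covers $k=\Q$ as
well. For $k\neq\Q$ we have not found an earlier power gain in the literature.
This case does not follow from \eqref{power}: restricting $z$ to a rational line
would give primes of size $B^{1+c}$ only, far below $B^m$.

Several ideas in the proof come from earlier work. The passage from large friable
divisors to large prime factors is due to Erd\H{o}s \cite{erdos}, and we use it in
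the manner of Heath-Brown \cite{hb}. Describing a root of $f$ through a generator
of an ideal, and varying the constant coordinate of that generator, is the device
of \cite{hooley3}, \cite{hb} and \cite{dm}. Our differencing step combines the
$q$-analogue of van der Corput's method, as used in \cite{hb}, with the switch to
a complementary divisor employed by Duke, Friedlander and Iwaniec \cite{dfi}.

Unlike these authors, we never factor the large modulus. We average over many
auxiliary primes, and each differencing exchanges one of them for a new variable
to that modulus. The outcome is a multilinear Kloosterman sum over very short
ranges. Over $\Z/q\Z$, sums of this kind were estimated by Bourgain and Garaev
\cite{bg1}, \cite{bg2}, with the help of sum-product theorems such as that of
\cite{bourgain}. Our rings are not cyclic and have many subrings. We use instead
Lemma \ref{reversal}, which holds in every finite abelian group and converts
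cancellation for products into cancellation for their reciprocals.

\section{Main results}\label{mr}

We write $|x|$ for the largest modulus of a conjugate of an algebraic number $x$,
and extend this to a norm on $k_\R=k\otimes\R$. The absolute norm of an ideal is
denoted by $\Nm$. We put $\Tr=\Tr_{k/\Q}$ and $e(x)=e^{2\pi ix}$, and
$\fd^{-1}$ is the inverse different of $k$. Let
\begin{equation*}
Z(B):=\{z\in\cO:|z|\leq B\},\qquad X:=B^m,
\end{equation*}
so that $\#Z(B)\asymp X$. Except in Corollary \ref{dichotomy}, the polynomial
$f\in\cO[t]$ is irreducible over $k$ and has degree $g\geq2$. Implied constants
may depend on $k$, on $f$, and on the parameters $J$ and $\eps$ introduced below.

\subsection{Large prime factors}

\begin{theorem}\label{main}
There are constants $c,c'>0$, depending only on $k$ and $f$, such that for all
sufficiently large $B$,
\begin{equation*}
\#\left\{z\in Z(B):P^+\left(\Nm_{k/\Q}f(z)\right)>B^{m+c}\right\}\geq c'B^m.
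\end{equation*}
\end{theorem}

This determines exactly which polynomials admit a power gain.

\begin{corollary}\label{dichotomy}
Let $f\in\cO[t]$ be non-constant. If $f$ splits into linear factors over $k$, then
$P^+(\Nm_{k/\Q}f(z))\ll B^m$ for all $z\in Z(B)$ with $f(z)\neq0$. Otherwise the
conclusion of Theorem \textup{\ref{main}} holds for $f$.
\end{corollary}

In an integral basis, $\Nm_{k/\Q}f(z)$ is a polynomial over $\Z$ in $m$ variables.
The Gaussian field gives the following example.

\begin{corollary}\label{gauss}
For every $g\geq2$ there is $c>0$ such that, for large $B$, the integer
\begin{equation*}
\left((x+iy)^g-2\right)\left((x-iy)^g-2\right)
\end{equation*}
has a prime factor larger than $B^{2+c}$ for $\gg B^2$ pairs $(x,y)\in\Z^2$ with
$x^2+y^2\leq B^2$.
\end{corollary}

\subsection{Friable divisors larger than the number of arguments}

Theorem \ref{main} is deduced from the case $\varpi=1$ of the next result.

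\begin{theorem}\label{friable}
Let $0<\varpi\leq1$. There are $\eta,\tau>0$, depending only on $k$, $f$ and
$\varpi$, with the following property. If $B$ is large, then for at least
$\tau\,\#Z(B)$ elements $z\in Z(B)$ the value $f(z)$ is divisible by an ideal of
norm at least $X^{1+\eta}$ whose prime factors all have norm at most $X^{\varpi}$.
\end{theorem}

\subsection{Multilinear Weyl sums over the roots of $f$}

Let $\theta$ be a root of $f$, let $K=k(\theta)$, and fix a positive integer
$\Delta$ with $\Delta\theta\in\cO_K$. Consider the principal ideals of $\cO_K$
whose norm is a rational prime not dividing $\Delta$. By the unit theorem, each of
them has a generator $\pi$ all of whose conjugates have modulus
$\asymp(\Nm\pi)^{1/(mg)}$, where $\Nm\pi$ is the norm of $\pi\cO_K$. Choose one
such generator for each ideal, and let $\Pi(M)$ be the set of those with
$M<\Nm\pi\leq2M$. The prime ideal theorem for the principal class
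\cite[Chapter 7]{nark} gives
\begin{equation}\label{pit}
\#\Pi(M)\asymp M/\log M\qquad(M\text{ large}).
\end{equation}

For such a $\pi$ we have $\pi\cO_K\cap\cO=(\Nm_{K/k}\pi)\cO$, and the two residue
fields coincide. Hence, if $\pi_0,\dots,\pi_J$ have distinct norms, the $z\in\cO$
with $z\equiv\theta\pmod{\pi_0\cdots\pi_J}$ form a single residue class
\begin{equation}\label{root}
z\equiv\nu\pmod d,\qquad d:=\Nm_{K/k}(\pi_0\cdots\pi_J).
\end{equation}
Every $z$ in this class satisfies $d\mid f(z)$.

\begin{theorem}\label{weylsum}
There are arbitrarily large integers $J$ for which the following holds whenever
$\eps>0$ is small enough in terms of $k$, $f$ and $J$. Put $\eps_i=6^i\eps$. Let
$T$ be large, and suppose that
\begin{equation}\label{ranges}
T^{6g}\leq M_0\leq T^{7g},\qquad
T^{1-2\eps_i}\leq M_i\leq T^{1-\eps_i}\quad(1\leq i\leq J).
\end{equation}
Let $h\in\fd^{-1}$ satisfy $0<|h|\leq T^{1/(2m)}$. Then for all complex
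coefficients $a_i(\pi)$ of modulus at most one,
\begin{equation}\label{weyleqn}
\sum_{\pi_0\in\Pi(M_0)}\cdots\sum_{\pi_J\in\Pi(M_J)}
a_0(\pi_0)\cdots a_J(\pi_J)\,e\left(\Tr\frac{h\nu}{d}\right)
\ll M_0\cdots M_J\,T^{-3\eps}.
\end{equation}
\end{theorem}

The intervals $(M_i,2M_i]$ are disjoint for large $T$, so \eqref{root} applies to
every term of \eqref{weyleqn}.

\section{Proof of the estimate for multilinear Weyl sums}\label{proofweyl}

\subsection{Two lemmas}

The first lemma is Weyl's inequality in several variables. It is the case of the
torus $\R/\Z$, with equal side lengths, of \cite[Theorem 8.6]{gt}. Here
$\|\cdot\|$ is the distance to the nearest integer.

\begin{lemma}\label{weyl}
For every $t\geq1$ there is $C=C(t)\geq1$ with the following property. Let
$Q\in\R[x_1,\dots,x_t]$ have degree at most one in each variable, let
$0<\delta<1/2$, and suppose that
\begin{equation*}
\Big|\sum_{1\leq x_1,\dots,x_t\leq N}e(Q(x_1,\dots,x_t))\Big|\geq\delta N^t.
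\end{equation*}
Then there is an integer $1\leq\ell\ll_t\delta^{-C}$ such that
$\|\ell\gamma\|\ll_t\delta^{-C}N^{-j}$ whenever $\gamma$ is the coefficient in $Q$
of a monomial of degree $j\geq1$.
\end{lemma}

The second lemma rests on a familiar principle from the entropy theory of random
walks \cite{kv}: a walk on a finite group cannot gain much entropy at every step.
We apply this principle to each path separately.

\begin{lemma}\label{reversal}
Let $G$ be a finite abelian group, let $\mu:G\to[0,1]$ have total mass at most
one, and let $F:G\to[0,1]$. Suppose that $0<\vartheta<1$ and that
\begin{equation}\label{forward}
\sum_{y\in G}\mu(y)F(ty)\leq\vartheta^3\qquad\text{for every }t\in G.
\end{equation}
Then for every $r\geq1$,
\begin{equation}\label{backward}
\sum_{y_1,\dots,y_r\in G}\mu(y_1)\cdots\mu(y_r)
F\left((y_1\cdots y_r)^{-1}\right)\leq r\vartheta+\vartheta^r\,\#G.
\end{equation}
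\end{lemma}

\begin{proof}
Put $x_j=(y_1\cdots y_j)^{-1}$, with $x_0=1$, and let $\mu_j$ be the image of
$\mu^{\otimes j}$ under $(y_1,\dots,y_j)\mapsto x_j$. Each $\mu_j$ has mass at most
one, and $\mu_0(1)=1$. For $0\leq j<r$, let $\iota_j(x,y)$ be $1$ if
\begin{equation*}
\vartheta\mu_j(x)\leq\mu_{j+1}(x/y),
\end{equation*}
and $0$ otherwise. If $\iota_j(x_j,y_{j+1})=0$ for every $j$, then
$\mu_r(x_r)<\vartheta^r$. Such tuples contribute at most $\vartheta^r\,\#G$ to
\eqref{backward}.

Now fix $j$, and consider the tuples with $\iota_j(x_j,y_{j+1})=1$. Fixing also
$y_{j+2},\dots,y_r$, we see that they contribute at most
$\max_{t\in G}\Sigma(t)$, where
\begin{equation*}
\Sigma(t)=\sum_{x}\mu_j(x)\sum_y\mu(y)\iota_j(x,y)F(tx/y).
\end{equation*}
Apply Cauchy's inequality in $x$. Drop $F$ from one copy of the inner sum and
$\iota_j$ from the other. This gives
\begin{align*}
\Sigma(t)^2&\leq\sum_{x,y,y'}\mu_j(x)\iota_j(x,y)\mu(y)\mu(y')F(tx/y')\\
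&\leq\vartheta^{-1}\sum_{x,y,y'}\mu_{j+1}(x/y)\mu(y)\mu(y')F(tx/y')\\
&=\vartheta^{-1}\sum_{v,y'}\mu_{j+1}(v)\mu(y')\sum_y\mu(y)F\left((tv/y')y\right)
\leq\vartheta^2,
\end{align*}
where we substituted $x=vy$ and used \eqref{forward}. Summing over $j$ proves the
lemma.
\end{proof}

We now fix the parameters for the rest of this section. Let
\begin{equation}\label{parameters}
s=7mg^2+g,\qquad C=C(ms),\qquad J=rs,
\end{equation}
where $r$ is any integer with $r\geq49Cm^2g^3+1$. Let
$\omega_1=1,\omega_2,\dots,\omega_m$ be a $\Z$-basis of $\cO$, and put
\begin{equation*}
I(L):=\Big\{\sum_ix_i\omega_i:x_i\in\Z,\ 1\leq x_i\leq L\Big\},\qquad
N:=\lfloor T^{1/m}\rfloor,\qquad I:=I(N).
\end{equation*}
Thus $\#I=N^m\asymp T$.

\subsection{A reciprocity formula along the translates of $\cO$}

For $y\in\Pi(M_0)$, let $\Phi(y)$ be the sum of the terms of \eqref{weyleqn} with
$\pi_0=y$. Put $\Phi(y)=0$ for all other $y\in\cO_K$. Then
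$\Phi(y)\ll M_1\cdots M_J$, and the left-hand side of \eqref{weyleqn} equals
\begin{equation}\label{lines}
\frac1{\#I}\sum_{\substack{\alpha\in\cO_K\\|\alpha|\leq A}}\
\sum_{n\in I}\Phi(n+\alpha),
\end{equation}
where $A$ is a large constant multiple of $M_0^{1/(mg)}$. We have
$N^6\leq A\ll N^7$, and there are $O(M_0)$ values of $\alpha$.

Call $\alpha$ \emph{separated} if $|\sigma\alpha-\sigma'\alpha|\geq A^{1-1/(2g)}$
for any two distinct embeddings $\sigma,\sigma'$ of $K$ which agree on $k$; here
the bars denote the usual modulus. Each $\sigma-\sigma'$ is a non-zero linear form
on $\cO_K$. Hence only $O(M_0A^{-1/(2g)})$ of the $\alpha$ in \eqref{lines} fail to
be separated, and their contribution is acceptable when $\eps$ is small. It
therefore suffices to prove that
\begin{equation}\label{goal}
\sum_{n\in I}\Phi(n+\alpha)\ll TM_1\cdots M_J\,T^{-3\eps}
\end{equation}
uniformly for separated $\alpha$.

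Fix such an $\alpha$. Its conjugates over $k$ are distinct, so $K=k(\alpha)$.
Define
\begin{equation*}
P(t):=\Nm_{K/k}(t+\alpha)\in\cO[t],\qquad
\rho:=\frac{\theta}{P'(-\alpha)},\qquad
q:=\Delta\left|\Nm_{K/\Q}P'(-\alpha)\right|.
\end{equation*}
Then $q\rho\in\cO_K$. Moreover $q\ll A^{mg(g-1)}$, and every conjugate of
$P'(-\alpha)$ has modulus at least $A^{g-3/2}$. So for large $T$,
\begin{equation}\label{sizes}
q\leq N^{7mg^2},\qquad|\rho|\ll A^{3/2-g}.
\end{equation}
Introduce the finite ring and the additive character
\begin{equation*}
\cR:=\cO[\alpha]/q\cO[\alpha],\qquad
\psi(x):=e\left(-\Tr_{K/\Q}(h\rho x)\right)\quad(x\in\cR).
\end{equation*}
The character is well defined because $q\rho\in\cO_K$ and $h\in\fd^{-1}$. We write
$y(n)=n+\alpha$. A bar over an argument of $\psi$ denotes the inverse in $\cR$.

The integer $q$ has $O(1)$ prime factors larger than $T^{1/2}$. So each
$\Pi(M_i)$ contains $O(1)$ elements whose norm divides $q$. Deleting them changes
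the left-hand side of \eqref{goal} by $O(T^{1/2}M_1\cdots M_J)$, and we assume from
now on that this has been done.

\begin{lemma}\label{reciprocity}
There is a polynomial $u\in\cO[t]$, depending only on $\alpha$, with the following
property. Let $\pi_0=y(n)\in\Pi(M_0)$ with $n\in I$. For $1\leq i\leq J$, let
$\pi_i\in\Pi(M_i)$, put $b_i=\Nm_{K/k}\pi_i$, and choose $\nu_i\in\cO$ with
$\nu_i\equiv\theta\pmod{\pi_i}$. Then
\begin{equation}\label{recipeqn}
e\left(\Tr\frac{h\nu}{d}\right)
=\psi\left(\overline{b_1\cdots b_J\,y(n)}\right)
\prod_{i=1}^Je\left(\Tr\frac{hv_i}{b_i}\right)+O(N^{-5}),
\end{equation}
where $v_i\in\cO$ is determined modulo $b_i$ by
\begin{equation}\label{vi}
v_i\,qP(n)\prod_{l\neq i}b_l\equiv q\nu_i-u(n)\pmod{b_i}.
\end{equation}
\end{lemma}

\begin{proof}
The polynomial $P(t)/(t+\alpha)$ has coefficients in $\cO[\alpha]$, so
\begin{equation*}
u(t):=\Tr_{K/k}\left(q\rho\,\frac{P(t)}{t+\alpha}\right)
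\end{equation*}
lies in $\cO[t]$. By Lagrange interpolation, $u(-\alpha)=q\rho P'(-\alpha)=q\theta$.
Hence $u(n)\equiv q\theta\equiv q\nu$ modulo $\pi_0=n+\alpha$. Since
$\pi_0\cO_K\cap\cO=P(n)\cO$, the element
\begin{equation*}
v:=\frac{q\nu-u(n)}{P(n)}
\end{equation*}
lies in $\cO$. With $b=b_1\cdots b_J$ we have $d=P(n)b$, and therefore
\begin{equation}\label{split}
\frac{\nu}{d}=\frac{v}{qb}+\frac1b\Tr_{K/k}\frac{\rho}{\pi_0}.
\end{equation}
All conjugates of $\pi_0$ have modulus $\asymp A$, and all those of $b$ have
modulus $\gg1$. By \eqref{sizes}, the last term of \eqref{split} thus contributes
$O(|h|/A)=O(N^{-5})$ to $\Tr(h\nu/d)$.

The elements $q,P(n),b_1,\dots,b_J$ generate pairwise coprime ideals. By the
Chinese remainder theorem,
\begin{equation*}
\frac{v}{qb}\equiv\frac{v_0}{q}+\sum_{i=1}^J\frac{v_i}{b_i}\pmod{\cO},
\end{equation*}
where $v_1,\dots,v_J$ satisfy \eqref{vi} and $v_0\,bP(n)\equiv-u(n)\pmod q$.
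Choose $w\in\cO$ with $wbP(n)\equiv1\pmod q$. Then $x=wP(n)/y(n)$ lies in
$\cO[\alpha]$ and represents the inverse of $b\,y(n)$ in $\cR$. Also
$v_0\equiv-wu(n)=-\Tr_{K/k}(q\rho x)\pmod q$. Hence $e(\Tr(hv_0/q))=\psi(x)$, which
proves \eqref{recipeqn}.
\end{proof}

\subsection{Exchanging the moduli for new variables}

Let $\cB_i=\{\Nm_{K/k}\pi:\pi\in\Pi(M_i)\}$ for $1\leq i\leq J$. This set has
$O(M_i)$ elements. Each $b\in\cB_i$ satisfies $|b|\ll M_i^{1/m}$, is a unit in
$\cR$, and generates a prime ideal of $\cO$ of norm larger than $T^{1/2}$.

For $0\leq j\leq J$ and $\xi\in\cO$, consider sums of the form
\begin{equation}\label{class}
\sum_{\substack{b_i\in\cB_i\\(j<i\leq J)}}\ \sum_{n_0,\dots,n_j\in\cO}\
\prod_{l=0}^jw_l(n_l)\prod_{i=j+1}^JU_i\cdot
\psi\left(\xi\,\overline{b_{j+1}\cdots b_J\,y(n_0)\cdots y(n_j)}\right),
\end{equation}
subject to the following two conditions.
\begin{enumerate}
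\item[(a)] Each $w_l$ is bounded by one in modulus, and is supported on those
$n\in I$ for which $y(n)$ is a unit of $\cR$.
\item[(b)] Each $U_i$ is bounded by one in modulus. It is a function of
$b_i\in\cB_i$ and of the residue classes modulo $b_i$ of all the other summation
variables, and it is defined for all values of these classes.
\end{enumerate}
Let $S_j(\xi)$ be the supremum of the modulus of \eqref{class} over all such $w_l$
and $U_i$, divided by $T^{j+1}M_{j+1}\cdots M_J$.

The sum in \eqref{goal} is of this type. Indeed, take $w_0(n)=a_0(y(n))$ if
$y(n)\in\Pi(M_0)$ and $n\in I$, and $w_0(n)=0$ otherwise. Take
\begin{equation*}
U_i=\frac1g\sum_{\substack{\pi_i\in\Pi(M_i)\\ \Nm_{K/k}\pi_i=b_i}}
a_i(\pi_i)\,e\left(\Tr\frac{hv_i}{b_i}\right),
\end{equation*}
and interpret this as $0$ when the coefficient of $v_i$ in \eqref{vi} is not
invertible modulo $b_i$. There are at most $g$ terms here, and \eqref{vi} shows
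that (b) holds. Lemma \ref{reciprocity} therefore gives
\begin{equation}\label{start}
\sum_{n\in I}\Phi(n+\alpha)\ll TM_1\cdots M_J\left(S_0(1)+N^{-5}\right).
\end{equation}

\begin{lemma}\label{exchange}
For $0\leq j<J$ and $\xi\in\cO$,
\begin{equation*}
S_j(\xi)^2\ll\frac{M_{j+1}}{T}+\frac{T}{M_{j+1}}\max_{\lambda}S_{j+1}(\xi\lambda),
\end{equation*}
where $\lambda$ runs over the non-zero elements of $\cO$ with
$|\lambda|\ll(T/M_{j+1})^{1/m}$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be a sum of the form \eqref{class}. Write $M=M_{j+1}$, $b=b_{j+1}$
and $n=n_j$, and collect the remaining variables in
$\mathbf{x}=(n_0,\dots,n_{j-1},b_{j+2},\dots,b_J)$. Put
\begin{equation*}
W(\mathbf{x})=\prod_{l<j}w_l(n_l),\qquad V=T^jM_{j+2}\cdots M_J.
\end{equation*}
We keep only the $O(V)$ values of $\mathbf{x}$ with $W(\mathbf{x})\neq0$. For
these, set
\begin{equation*}
\xi_{\mathbf{x}}=\xi\,\overline{b_{j+2}\cdots b_J\,y(n_0)\cdots y(n_{j-1})}\in\cR,
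\qquad\phi_{\mathbf{x},b}(n)=w_j(n)\prod_{i\geq j+2}U_i.
\end{equation*}
By (b), the function $\phi_{\mathbf{x},b}$ is defined for every $b\in\cO$.

Let $\cK=I((T/M)^{1/m})$, so that $\#\cK\asymp T/M$. Replace $n$ by $n+b\kappa$
and average over $\kappa\in\cK$. The factor $U_{j+1}$ is unchanged by this shift.
Since $|b\kappa|\ll N$, only $O(T)$ values of $n$ occur. Write
$y_\kappa=y(n+b\kappa)$. When $b,y_\kappa,y_{\kappa'}$ are units of $\cR$, we have
\begin{equation*}
\overline{b\,y_\kappa}-\overline{b\,y_{\kappa'}}
=(\kappa'-\kappa)\,\overline{y_\kappa y_{\kappa'}}.
\end{equation*}
Cauchy's inequality now gives
\begin{equation}\label{cauchy}
|\Sigma|^2\ll\frac{VMT}{(\#\cK)^2}\sum_{\mathbf{x}}|W(\mathbf{x})|^2
\sum_{b\in\cB_{j+1}}\sum_{n\in\cO}H(\mathbf{x},b,n),
\end{equation}
where, with a star denoting complex conjugation,
\begin{equation*}
H(\mathbf{x},b,n)=\sum_{\kappa,\kappa'\in\cK}
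\phi_{\mathbf{x},b}(n+b\kappa)\,\phi_{\mathbf{x},b}(n+b\kappa')^*\,
\psi\left(\xi_{\mathbf{x}}(\kappa'-\kappa)\,\overline{y_\kappa y_{\kappa'}}\right).
\end{equation*}

The expression $H$ makes sense for every $b\in\cO$, and it is always
non-negative. To see this, we may suppose that some $y_{\kappa_0}$ is a unit, as
$H=0$ otherwise. Since $y_\kappa$ is an affine function of $\kappa$,
\begin{equation*}
(\kappa'-\kappa)\,\overline{y_\kappa y_{\kappa'}}
=(\kappa_0-\kappa)\,\overline{y_\kappa y_{\kappa_0}}
-(\kappa_0-\kappa')\,\overline{y_{\kappa'}y_{\kappa_0}}.
\end{equation*}
So $H$ is the squared modulus of a sum over $\kappa$. We may therefore extend the
sum over $b$ in \eqref{cauchy} to all of $\cO$, with the weight
\begin{equation*}
\Lambda\Big(\sum_ix_i\omega_i\Big)=\prod_{i=1}^m\max\left(0,1-|x_i|/L\right).
\end{equation*}
Here $L$ is a constant multiple of $M^{1/m}$, chosen so that $\Lambda\geq2^{-m}$ on
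$\cB_{j+1}$. We have $\sum_b\Lambda(b)\ll M$. Hence the terms with
$\kappa=\kappa'$ contribute $O(VMT\,\#\cK)$ to the resulting sum over
$\mathbf{x},b,n$.

Next fix $\kappa\neq\kappa'$, put $\lambda=\kappa'-\kappa$, and change variables
from $(b,n)$ to
\begin{equation*}
n_j=n+b\kappa,\qquad n_{j+1}=n+b\kappa'.
\end{equation*}
Then $b=(n_{j+1}-n_j)/\lambda$. The weight becomes
$\Lambda_\lambda(n_{j+1}-n_j)$, where $\Lambda_\lambda(x)=\Lambda(x/\lambda)$ for
$x\in\lambda\cO$ and $\Lambda_\lambda(x)=0$ otherwise. The function $\Lambda$ is
positive definite on $\cO$, and extension by zero from a subgroup preserves this
property. As $\Lambda_\lambda(0)=1$, there is a probability measure $\mathsf{m}$
on the characters of the additive group $\cO$ such that
\begin{equation*}
\Lambda_\lambda(n_{j+1}-n_j)=\int\chi(n_j)^*\chi(n_{j+1})\,d\mathsf{m}(\chi).
\end{equation*}
For each $\chi$, the new weights $|w_l|^2$ $(l<j)$, $w_j\chi^*$ and $w_j^*\chi$
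satisfy (a).

It remains to check (b). Let $i\geq j+2$. The norm of $\lambda$ is
$O(T/M)=O(T^{2\eps_{j+1}})$, so $\lambda$ is invertible modulo the prime $b_i$.
The two copies of $U_i$ depend on $b$ only through its class modulo $b_i$, and
this class is $(n_{j+1}-n_j)\lambda^{-1}$. We substitute this expression before
expanding $\Lambda_\lambda$. The product of the two copies then satisfies (b) in
the new variables.

Finally, the argument of $\psi$ is now
$\xi\lambda\,\overline{b_{j+2}\cdots b_J\,y(n_0)\cdots y(n_{j+1})}$. So the pair
$(\kappa,\kappa')$ contributes at most $VT^2S_{j+1}(\xi\lambda)$ in modulus.
Altogether,
\begin{equation*}
|\Sigma|^2\ll(VMT)^2\left(\frac1{\#\cK}
+\frac TM\max_\lambda S_{j+1}(\xi\lambda)\right),
\end{equation*}
which is the assertion.
\end{proof}

\subsection{The multilinear Kloosterman sum}

After $J$ exchanges only the character $\psi$ is left. The next lemma shows that
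it is far from trivial. This is where the hypothesis $\theta\notin k$ is essential.

\begin{lemma}\label{order}
Let $t\in\cR^\times$, and let $\zeta\in\cO$ satisfy $0<|\zeta|\ll N^{3/2}$. Then the
character $x\mapsto\psi(\zeta tx)$ of $\cR$ has order $\gg N$.
\end{lemma}

\begin{proof}
Multiplication by $t$ is an automorphism of the additive group of $\cR$, so we may
take $t=1$. Consider the orthogonal complement of $1,\alpha,\dots,\alpha^{g-2}$
for the trace form of $K/k$. It has dimension one, and by Euler's formula it
contains $1/P'(-\alpha)$. Since $\theta\notin k$, it does not contain $\rho$. Hence
there is $0\leq j\leq g-2$ such that
\begin{equation*}
\beta:=\Tr_{K/k}(\rho\alpha^j)\neq0.
\end{equation*}
By \eqref{sizes}, $|\beta|\ll A^{-1/2}\leq N^{-3}$.

Let $\ell$ be the order of the character. Evaluating it on $\alpha^j\cO$ shows
that $\ell h\zeta\beta\in\fd^{-1}$. This is a non-zero element of a fixed lattice.
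Thus
\begin{equation*}
1\ll|\ell h\zeta\beta|\ll\ell N^{1/2}N^{3/2}N^{-3}=\ell/N.\qedhere
\end{equation*}
\end{proof}

\begin{lemma}\label{kloosterman}
If $\xi\in\cO$ and $0<|\xi|\leq N^{1/2}$, then $S_J(\xi)\ll N^{-1/(14C)}$.
\end{lemma}

\begin{proof}
Let $\chi$ be any of the characters in Lemma \ref{order}. We first show that for
large $N$,
\begin{equation}\label{products}
\Big|\sum_{n_1,\dots,n_s\in I}\chi\left(y(n_1)\cdots y(n_s)\right)\Big|
<N^{ms-1/(2C)}.
\end{equation}
Write $\chi(x)=e(\gamma(x))$, where $\gamma:\cO[\alpha]\to q^{-1}\Z$ is additive.
Then $\gamma(y(n_1)\cdots y(n_s))$ is a polynomial in the $ms$ coordinates of
$n_1,\dots,n_s$, of degree at most one in each. Every number
\begin{equation}\label{coeffs}
\gamma\left(\alpha^j\omega_{i_1}\cdots\omega_{i_{s-j}}\right)\qquad(0\leq j\leq g-1)
\end{equation}
is the coefficient of a monomial of degree $s-j\geq7mg^2+1$.

Suppose that \eqref{products} fails. Lemma \ref{weyl}, with
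$\delta=N^{-1/(2C)}$, gives $1\leq\ell\ll N^{1/2}$ such that $\ell$ times each
number \eqref{coeffs} is within $O(N^{-7mg^2-1/2})$ of an integer. By
\eqref{sizes} this distance is less than $1/q$, so it is zero. The arguments of
$\gamma$ in \eqref{coeffs} span $\cO[\alpha]$ over $\Z$. Hence $\chi^\ell$ is
trivial, contrary to Lemma \ref{order}. This proves \eqref{products}.

Now consider a sum \eqref{class} with $j=J$, and define $F:\cR\to[0,1]$ by
\begin{equation*}
F(x)=\Big|N^{-m}\sum_{n\in I}w_0(n)\,\psi\left(\xi x\,\overline{y(n)}\right)\Big|^2.
\end{equation*}
Let $G=\cR^\times$. For $y\in G$, let $\mu(y)$ be the proportion of
$(n_1,\dots,n_s)\in I^s$ with $y(n_1)\cdots y(n_s)=y$. For $t\in G$, positivity
gives
\begin{equation*}
\sum_{y\in G}\mu(y)F(ty)\leq N^{-ms}\sum_{n_1,\dots,n_s\in I}
F\left(t\,y(n_1)\cdots y(n_s)\right).
\end{equation*}
Expand $F$ as a sum over pairs $n,n'$. The pairs with $n=n'$ contribute at most
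$N^{-m}$. A pair with $n\neq n'$ gives the character
\begin{equation*}
x\mapsto\psi\left(\xi(n'-n)\,t\,\overline{y(n)y(n')}\,x\right),
\end{equation*}
to which \eqref{products} applies. So for large $N$ the hypothesis \eqref{forward}
holds with $\vartheta=N^{-1/(7C)}$.

By \eqref{sizes}, $\#G\leq q^{mg}\leq N^{7m^2g^3}$. Our choice of $r$ thus gives
$\vartheta^r\,\#G\leq\vartheta$. Apply Cauchy's inequality in $n_1,\dots,n_J$, and
group these $J=rs$ variables into $r$ blocks of length $s$. The squared modulus of
\eqref{class}, divided by $N^{2m(J+1)}$, is then at most the left-hand side of
\eqref{backward}. By Lemma \ref{reversal} this is at most $(r+1)\vartheta$.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{weylsum}}]
Take $J$ as in \eqref{parameters}. Starting from $S_0(1)$, apply Lemma
\ref{exchange} $J$ times. The multipliers which occur at stage $j$ are non-zero
products $\xi=\lambda_1\cdots\lambda_j$ with $|\lambda_i|\ll T^{2\eps_i/m}$. Let
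$S_j$ be the maximum of $S_j(\xi)$ over these.

If $\eps$ is small and $T$ is large, then $|\xi|\leq N^{1/2}$ throughout, and
Lemma \ref{kloosterman} gives $S_J\ll T^{-3\eps_J}$. Suppose that
$S_{j+1}\ll T^{-3\eps_{j+1}}$. By Lemma \ref{exchange} and \eqref{ranges},
\begin{equation*}
S_j^2\ll T^{-\eps_{j+1}}+T^{2\eps_{j+1}}T^{-3\eps_{j+1}}\ll T^{-6\eps_j}.
\end{equation*}
By descending induction, $S_0(1)\ll T^{-3\eps}$. Together with \eqref{start} this
proves \eqref{goal}, and hence the theorem.
\end{proof}

\section{Proofs of the results on divisors and prime factors}\label{proofmain}

\begin{proof}[Proof of Theorem \textup{\ref{friable}}]
Choose $J\geq7g/\varpi$ and a small $\eps$ for which Theorem \ref{weylsum} holds.
Define $T$ by
\begin{equation*}
X=T^{J+6g+1}.
\end{equation*}
Let $\mathcal{M}$ be the set of tuples $(M_0,\dots,M_J)$ of powers of two such
that $M_1,\dots,M_J$ satisfy \eqref{ranges} and
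\begin{equation*}
XT^{\eps}\leq M:=M_0\cdots M_J\leq XT^{2\eps}.
\end{equation*}
For small $\eps$ these conditions force $T^{6g+1}\leq M_0\leq T^{6g+2}$, so $M_0$
satisfies \eqref{ranges} too. We have $\#\mathcal{M}\asymp(\log X)^{J+1}$.

Let $D(z)$ be the number of tuples
$(\pi_0,\dots,\pi_J)\in\Pi(M_0)\times\cdots\times\Pi(M_J)$, taken over all members
of $\mathcal{M}$, such that $z\equiv\theta\pmod{\pi_0\cdots\pi_J}$. For
$z\in Z(B)$, the non-zero algebraic integer $\Delta(z-\theta)$ has norm $O(X^g)$.
It therefore has $O(1)$ prime ideal factors of norm larger than $T^{1/2}$, and so
\begin{equation}\label{bounded}
D(z)\ll1.
\end{equation}
If $D(z)>0$, then $f(z)$ has a divisor $d$ as in \eqref{root}. Its norm is at least
$XT^\eps=X^{1+\eta}$, where $\eta=\eps/(J+6g+1)$. Its prime factors have norm at
most $2T^{7g}\leq X^\varpi$.

Fix a smooth function $\Omega\geq0$ on $k_\R$, not identically zero, which is
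supported in $|x|\leq1$. By \eqref{bounded}, it is enough to show that
\begin{equation}\label{lower}
\sum_{z\in\cO}\Omega(z/B)D(z)\gg X.
\end{equation}
Normalise the measure on $k_\R$ so that $\cO$ has covolume one, and put
$\widehat\Omega(y)=\int\Omega(x)e(-\Tr(xy))\,dx$. Poisson summation gives
\begin{equation}\label{poisson}
\sum_{z\equiv\nu\,(\mathrm{mod}\,d)}\Omega(z/B)
=\frac{X}{|\Nm_{k/\Q}d|}\sum_{h\in\fd^{-1}}
\widehat\Omega\left(\frac{Bh}{d}\right)e\left(\Tr\frac{h\nu}{d}\right).
\end{equation}
By \eqref{pit}, the terms with $h=0$ contribute $\gg X(\log X)^{-J-1}$ for each
member of $\mathcal{M}$, and hence $\gg X$ in all.

Now fix a member of $\mathcal{M}$. All conjugates of $d$ have modulus
$\asymp M^{1/m}$, so $|Bh/d|\gg|h|T^{-2\eps/m}$. Since $\widehat\Omega$ decays
rapidly, the terms with $|h|>T^{5\eps/(2m)}$ contribute $O(X/T)$. There remain
$O(T^{5\eps/2})$ non-zero values of $h$.

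For each of these we separate the variables by Mellin inversion. The point
$x=M^{-1/m}d$ lies in a fixed compact subset of $k_\R^\times$. Let
$\Upsilon\in C_c^\infty(k_\R^\times)$ be equal to one on this subset. Since
$\widehat\Omega$ is a Schwartz function, each derivative of
\begin{equation*}
x\mapsto\Upsilon(x)\,|\Nm_{k/\Q}x|^{-1}\,\widehat\Omega(y/x)
\end{equation*}
is bounded uniformly in $y\in k_\R$. This function is therefore an integral of
unitary characters $\chi(x)$ of $k_\R^\times$ against a measure of total variation
$O(1)$. Take $y=BM^{-1/m}h$, and note that
\begin{equation*}
\chi(M^{-1/m}d)=\chi(M^{-1/m})\prod_{i=0}^J\chi(\Nm_{K/k}\pi_i).
\end{equation*}
Theorem \ref{weylsum}, with $a_i(\pi)=\chi(\Nm_{K/k}\pi)$, shows that each $h$
contributes $O(XT^{-3\eps})$.

The total contribution of the non-zero frequencies in \eqref{poisson} is thus
$O(XT^{-\eps/2}(\log X)^{J+1})=o(X)$. This proves \eqref{lower}.
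\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{main}}]
Choose a constant $C_1\geq1$ such that $Y=C_1X$ satisfies
$|\Nm_{k/\Q}f(z)|\leq Y^g$ for all $z\in Z(B)$. Let $\mathfrak{s}(z)$ be the part
of the ideal $f(z)\cO$ composed of primes of norm at most $Y$, and put
\begin{equation*}
\sigma(z)=\frac{\log\Nm\mathfrak{s}(z)}{\log X}.
\end{equation*}

We first bound the mean of $\sigma$. By the finiteness of the class group and the
unit theorem, every non-zero ideal $\fa$ of $\cO$ has a $\Z$-basis of elements of
size $O((\Nm\fa)^{1/m})$. Hence a residue class modulo $\fa$ contains
\begin{equation*}
\frac{\#Z(B)}{\Nm\fa}+O\left(\left(\frac{X}{\Nm\fa}\right)^{1-1/m}+1\right)
\end{equation*}
elements of $Z(B)$. Let $\varrho(\fa)$ be the number of roots of $f$ modulo $\fa$.
Hensel's lemma gives $\varrho(\fp^j)\ll1$. For all but finitely many $\fp$, the
number $\varrho(\fp)$ counts the primes of $K$ above $\fp$ with the same norm as
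$\fp$. So Mertens' theorem for $K$ gives
\begin{equation*}
\sum_{\Nm\fp\leq Y}\ \sum_{j\geq1}\frac{\varrho(\fp^j)\log\Nm\fp}{(\Nm\fp)^j}
\leq\log X+O(1).
\end{equation*}
Now sum the lattice point estimate, with weight $\log\Nm\fp$, over the roots of $f$
modulo those $\fp^j$ with $\Nm\fp\leq Y$ and $(\Nm\fp)^j\leq Y^g$. The terms $O(1)$
contribute $O(\log X)$ for each $\fp$, hence $O(X)$ in all. For $m\geq2$, the
other error terms contribute $O(X^{1-1/m}Y^{1/m})=O(X)$. Therefore
\begin{equation}\label{mean}
\sum_{z\in Z(B)}\sigma(z)\leq(1+o(1))\,\#Z(B).
\end{equation}

By Theorem \ref{friable} with $\varpi=1$, the set
$\mathcal{T}=\{z\in Z(B):\sigma(z)\geq1+\eta\}$ has at least $\tau\,\#Z(B)$
elements. Put $\delta=\tau/(2g)$. Let $\mathcal{E}$ be the set of $z\in Z(B)$ for
which $f(z)$ has a prime ideal factor of norm larger than $X^{1+\delta}$.

For all but $o(X)$ elements $z\in Z(B)$, every conjugate of $z$ has modulus at
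least $B/\log B$, and then $|\Nm_{k/\Q}f(z)|=X^{g+o(1)}$. Take such a $z$ outside
$\mathcal{E}$. Let $j$ be the number of prime ideal factors of $f(z)$ of norm
larger than $Y$, counted with multiplicity. The choice of $Y$ gives $j\leq g-1$,
and
\begin{equation*}
g-j-g\delta-o(1)\leq\sigma(z)\leq g-j+o(1).
\end{equation*}
In particular, $\sigma(z)\geq1-g\delta-o(1)$. If also $z\in\mathcal{T}$, then the
upper bound forces $j\leq g-2$, so that $\sigma(z)\geq2-g\delta-o(1)$. Comparison
with \eqref{mean} gives
\begin{equation*}
\#Z(B)\geq(1-g\delta)\left(\#Z(B)-\#\mathcal{E}\right)
+\#\mathcal{T}-\#\mathcal{E}-o(X).
\end{equation*}
It follows that
\begin{equation}\label{many}
\#\mathcal{E}\geq\left(\tau/4-o(1)\right)\#Z(B).
\end{equation}

It remains to see that the large prime ideal has degree one for almost all
$z\in\mathcal{E}$. We use the following theorem of Ekedahl \cite{ekedahl}; see also
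\cite[Lemma 5.1]{poonen}. Let $F_1,F_2\in\Z[x_1,\dots,x_m]$ be coprime over $\Q$.
Then the upper density of the points of $\Z^m$ at which $F_1$ and $F_2$ have a
common prime factor larger than $R$ tends to zero as $R\to\infty$.

Take
\begin{equation*}
F_1=\Nm_{k/\Q}f(x_1\omega_1+\dots+x_m\omega_m),\qquad
F_2=\partial F_1/\partial x_1.
\end{equation*}
Up to a constant, $F_1$ is a product of linear factors indexed by the embeddings
of $K$. These factors are distinct, and they are monic in $x_1$ because
$\omega_1=1$. So $F_1$ and $F_2$ are coprime.

Suppose that $\fp\mid f(z)$, where $\Nm\fp>X^{1+\delta}$ and $\fp$ has degree at
least two over the rational prime $p$. Then $p\geq(\Nm\fp)^{1/m}>B$. Also $p^2$
divides the norms of both $f(z)$ and $f(z+p)$. By Taylor's formula, $p$ divides
both $F_1$ and $F_2$ at the coordinates of $z$. This happens for only $o(X)$
elements of $Z(B)$. For every other $z\in\mathcal{E}$, the norm of $f(z)$ has a
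prime factor larger than $X^{1+\delta}$. In view of \eqref{many}, the theorem
follows with $c=m\delta$.
\end{proof}

\begin{proof}[Proof of Corollary \textup{\ref{dichotomy}}]
A non-zero integer multiple of $f$ is a product of polynomials in $\cO[t]$ which
are irreducible over $k$. A linear factor has norm $O(B^m)$ on $Z(B)$, which gives
the first assertion. If some factor is not linear, apply Theorem \ref{main} to it
and discard the finitely many zeros of $f$.
\end{proof}

\begin{proof}[Proof of Corollary \textup{\ref{gauss}}]
The real field $\Q(2^{1/g})$ has degree $g$ and does not contain $i$. Hence
$t^g-2$ is irreducible over $\Q(i)$, and Theorem \ref{main} applies with $m=2$.
\end{proof}

\section{Concluding remarks}\label{cr}

(1) The constant $c$ in Theorem \ref{main} is extremely small, and we have not
computed it. Each use of Lemma \ref{exchange} divides the saving in the exponent by
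six, and the bound \eqref{bounded} is wasteful. One expects prime factors of size
$B^{mg-o(1)}$, and nothing here approaches that.

\medskip

(2) Theorem \ref{weylsum} needs moduli with many prime factors of prescribed
sizes. It says nothing about the distribution of the roots of $f$ modulo primes.
With $J=0$, Lemma \ref{reciprocity} leads to a single incomplete Kloosterman sum,
for which Lemma \ref{reversal} gives no information.

\medskip

(3) The linear parts of the factors of $\Nm_{k/\Q}f(z)$ are the embeddings of $k$.
For this reason the lattices in \eqref{poisson} are ideals, and their shapes stay
in a compact set. For a general binary form, the corresponding lattices have
varying shapes, and one would need their equidistribution on the modular surface
with a power saving. Our method does not provide this, so it does not sharpen the
theorem of Greaves quoted in the introduction.

\end{document}
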